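\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\fr}[1]{\mathfrak{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

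\begin{document}

\title[Which Coherent Systems Have a Nyquist Density?]
{Which Wavelets and Coherent Systems \\ Have a Nyquist Density?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For Gabor systems a critical density, the Nyquist density, separates frames from Riesz sequences. This paper determines the coherent systems of connected Lie groups for which such a density can exist. Either the group is amenable and unimodular, or it acts transitively on the hyperbolic plane with amenable kernel and the coefficient space is a module over the bounded analytic functions. In the two classes that we identify, a density theorem holds for localized generators. For every other coherent system, some subsystem is both a union of $M$ Riesz sequences and a disjoint union of $M+1$ frames, so that no additive notion of density can separate the two. In particular, a wavelet for the Hardy space has a Nyquist density if and only if it is a generalized Cauchy wavelet, and no wavelet for $L^2(\R)$ has one.
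\end{abstract}

\maketitle

\section{Introduction}

A Gabor frame has Beurling density at least one, and a Gabor Riesz sequence has density at most one. Balan, Casazza, Heil, and Landau \cite{BCHL06} traced this phenomenon to an exact identity: if $\{g_\lambda\}$ is a Gabor frame with canonical dual $\{\tilde g_\lambda\}$, then the numbers $\ip{g_\lambda}{\tilde g_\lambda}$ add up to one per unit volume of phase space. Whether wavelets obey a similar law is a question that goes back to Daubechies \cite{Dau90}, \cite{Dau92}. It can be asked of any \emph{coherent system} $\{\pi(x)g\}_{x\in G}$, that is, of any orbit of a unitary representation that is a continuous frame.

One difficulty is that a general group offers many inequivalent definitions of density. We avoid it by isolating a consequence that they all share. If some density separates frames from Riesz sequences, then a union of $M$ Riesz sequences cannot be split into $M+1$ frames. We call this the \emph{counting property}. Our results are the following.

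\medskip
\begin{enumerate}
\item[(a)] \emph{A classification for all connected Lie groups} (Theorem~\ref{main}). The counting property fails unless $G$ is amenable and unimodular or the system is of \emph{analytic type}, meaning that it is built on the function theory of the upper half-plane. No irreducibility, smoothness, or decay is assumed. In the two remaining cases a density theorem holds for every $\ell^2$-localized generator.

\medskip
\item[(b)] \emph{The Nyquist problem for wavelets} (Theorem~\ref{wavelets}). An admissible $\psi\in H^2(\R)$ has a Nyquist density if and only if $\hat\psi(\omega)=C\omega^se^{-z\omega}$. Every other wavelet for $H^2(\R)$, and every wavelet for $L^2(\R)$, generates a frame that is uniformly sparser than one of its Riesz sequences.

\medskip
\item[(c)] \emph{Higher dimensions and discrete series} (Corollary~\ref{others}). No isotropic wavelet in dimension $d\ge2$ and no shearlet has a Nyquist density. Among all vectors in all discrete series of noncompact simple Lie groups, only the extreme weight vectors for $\fr{sl}_2(\R)$ can have one.
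\end{enumerate}

\subsection{Outline}
We first recall what was known. Density theorems begin with Landau \cite{Lan67} and, for irregular Gabor systems, with \cite{RS95}, \cite{CDH99}. They extend to localized kernels on spaces with thin annuli \cite{FGHKR17} and to unimodular groups \cite{ER25}, where amenability is what produces Beurling densities. Some hypothesis like localization is needed for the lower density of frames \cite{BeV26}. For orbits of lattice subgroups there is a density theorem without amenability \cite{Bek04}, \cite{RV22}, \cite{AS22}.

For wavelets the evidence pointed both ways. Seip's theorem for Bergman spaces \cite{Sei93} gives the Cauchy wavelets a Nyquist density; see \cite{AS22} for his earlier conjecture and its relation to traces of localization operators. On the other hand, the Meyer wavelet generates Riesz bases over an interval of densities \cite{Dau90}, and Balan \cite{Bal97} extended this stability to a class of wavelet bases. For general wavelets, the necessary conditions of \cite{HK03}, \cite{Kut07} give positive density or involve the frame bounds. The perturbation examples start from a wavelet basis, and they leave open which wavelets have a critical density. The family that we find is known in another role, as the wavelets whose transforms are analytic \cite{HKPA19}.

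Section~\ref{defsec} contains the definitions and the main theorem. Section~\ref{possec} proves its positive part by a trace comparison in the tradition of \cite{Lan67}, \cite{RS95}. This part is essentially known for amenable unimodular groups and for Cauchy wavelets. Our main contribution is the converse.

The converse starts from the numbers $\ip{g_\lambda}{\tilde g_\lambda}$ of \cite{BCHL06}. In Section~\ref{weightsec} we show that they can be rounded to the counting functions of frames and of Riesz sequences. We then vary them by reweighting the coherent system. If reweighting can raise them everywhere on average, the counting property fails. If it cannot, all Gram determinants of the system are stationary under a certain deformation. Section~\ref{rigidsec} shows that this stationarity forces an analytic structure. Section~\ref{appsec} contains the applications, and the rounding theorem is proved in Appendix~\ref{appendix}.

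\subsection{General Notation}
Throughout, $G$ is a connected Lie group with left Haar measure $dx$ and a left-invariant Riemannian metric. We write $|E|$ for Haar measure and $B_r(x)$ for balls, with $B_r=B_r(e)$. For a closed subgroup $P$ with left Haar measure $du$, set $w_P=|\det\Ad_P|$. Then
$$\int_Pf(uv)\,du=w_P(v)\int_Pf(u)\,du,\qquad \int_Pf(u^{-1})\,du=\int_Pf(u)\,w_P(u)\,du.$$
For a function $f$ on $G$, the average $f^\flat(x)=\int_Pf(u^{-1}x)\,du$ is a function on $P\backslash G$. By Weil's formula, the relation
\begin{equation}\label{weil}
\int_Gf\,d\rho=\int_{P\backslash G}f^\flat\,d\nu
\end{equation}
matches the Radon measures $\nu$ on $P\backslash G$ with the Radon measures $\rho$ on $G$ that satisfy $\rho(uE)=w_P(u)\rho(E)$ for $u\in P$.

The upper half-plane is $\C_+$. The subgroup $\Aff\subset\PSL$ consists of the maps $(b,a)\colon z\mapsto az+b$ with $a>0$, and $w_{\Aff}(b,a)=a$. Its automorphisms are
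\begin{equation}\label{auto}
(b,a)\mapsto(\kappa b+c(1-a),\,a),\qquad \kappa\in\R\setminus\{0\},\ c\in\R.
\end{equation}
Each is conjugation by $z\mapsto\kappa z+c$, and so extends to $\PSL$.

\subsection{Notation for Frames and Coherent Systems}
Let $\pi$ be a strongly continuous unitary representation of $G$ on a separable Hilbert space $H\ne0$, and write $g_x=\pi(x)g$. We call $\{g_x\}_{x\in G}$ a \emph{coherent system} if $S=\int g_x\otimes g_x\,dx$ is bounded and invertible, where $(f\otimes f)v=\ip{v}{f}f$. Projective representations are included by passing to a central extension by the circle.

The operator $S$ commutes with $\pi$. After replacing $g$ by a multiple of $S^{-1/2}g$ and rescaling $dx$, we may and do assume that
$$S=I,\qquad\norm{g}=1.$$
This does not change which subsystems are frames or Riesz sequences. Nor does it change the \emph{coefficient space} $\Vc=\{x\mapsto\ip{f}{g_x}:f\in H\}$. This is a closed left-invariant subspace of $L^2(G)$ with reproducing kernel $K(x,y)=\ip{g_y}{g_x}$. We say that $\Lambda\subset G$ is a frame, or a Riesz sequence, if $\{g_\lambda\}_{\lambda\in\Lambda}$ is one. Frames are always frames for all of $H$.

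\section{Density, Localization, and Analytic Type}\label{defsec}

\subsection{Density}
Let $P$ be a closed amenable subgroup with $P\backslash G$ compact, and let $h>0$ be a continuous function on $G$ with $h(ux)=w_P(u)h(x)$ for $u\in P$. When $G$ is amenable, densities always refer to $P=G$ and $h=w_G$. Put $d\rho=h\,dx$ and $h(F)=\sum_{x\in F}h(x)$. Let $\partial_r\Omega$ be the set of points within distance $r$ of both $\Omega$ and its complement. Fix bounded Borel sets $\Omega_n$ of positive measure with
$$\rho(\partial_r\Omega_n)/\rho(\Omega_n)\to0\qquad\text{for every }r.$$
Such sets exist: take $\Omega_n'C$, where $\Omega_n'$ is a strong right F{\o}lner sequence in $P$ (see \cite{EG67}) and $C$ is a bounded Borel section of $P\backslash G$. Our results hold for every choice of $\Omega_n$.

\begin{definition}[Density]
The \emph{lower and upper densities} of $\Lambda\subset G$ are
$$D^-(\Lambda)=\liminf_{n\to\infty}\inf_{u\in P}\frac{h(\Lambda\cap u\Omega_n)}{\rho(u\Omega_n)},\qquad
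D^+(\Lambda)=\limsup_{n\to\infty}\sup_{u\in P}\frac{h(\Lambda\cap u\Omega_n)}{\rho(u\Omega_n)}.$$
\end{definition}

\begin{example}
If $G$ is amenable and unimodular, these are the Beurling densities. For $G=\Aff$ we can take $\Omega_n=\{|b|\le n^2,\ 1/n\le a\le n\}$. Relative to $db\,da/a^2$, the grid $\{(\alpha^j\beta k,\alpha^j)\}_{j,k\in\mathbf Z}$ then has its usual affine density $1/(\beta\log\alpha)$.
\end{example}

\begin{definition}[Counting Property]
A coherent system has the \emph{counting property} if there is no $M\ge1$ and no set $\Lambda\subset G$ such that $\Lambda$ can be partitioned into $M$ Riesz sequences and also into $M+1$ frames.
\end{definition}

Suppose $d^-\le d^+$ are any set functions, with $d^-$ superadditive and $d^+$ subadditive on disjoint unions. If for some $0<c<\infty$ all frames have $d^-\ge c$ and all Riesz sequences have $d^+\le c$, then the counting property holds. Its failure therefore excludes every such notion of density.

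\subsection{Localization}
The following is the analogue for groups of the $\ell^2$-localization of \cite{BCHL06}.

\begin{definition}
The vector $g$ is \emph{$\ell^2$-localized} if the function $x\mapsto\sup_{y\in B_1(x)}|\ip{g}{g_y}|$ lies in $L^2(G)$.
\end{definition}

We use the next lemma both with and without localization. Write $S_\mu=\int g_x\otimes g_x\,d\mu(x)$.

\begin{lemma}\label{local}
Let $\mu$ range over a family of signed Radon measures such that $\sup_\mu|\mu|(B_r)<\infty$ for each $r$, $\sup_\mu\norm{S_{|\mu|}}<\infty$, and
$$\lim_{r\to\infty}\sup_\mu\int_{G\setminus B_r}|\ip{f}{g_x}|^2\,d|\mu|(x)=0,\qquad f\in H.$$
Let $\mu_r=\mu|_{B_r}$. Then $\sup_\mu\norm{q(S_\mu)g-q(S_{\mu_r})g}\to0$ for every polynomial $q$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $(S_\mu-S_{\mu_r})f\to0$ uniformly in $\mu$ and in $f$ from a compact set $E$. For fixed $r$, the vectors $S_{\mu_r}f$ lie in a multiple of the closed absolutely convex hull of $\{g_x:x\in B_r\}$, which is compact. Hence the set of all $S_\mu f$ with $f\in E$ is totally bounded. By induction, so is the set of all $S_\mu^ig$, for each $i$. Now use $S_\mu^j-S_{\mu_r}^j=\sum_{i<j}S_{\mu_r}^{j-1-i}(S_\mu-S_{\mu_r})S_\mu^i$.
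\end{proof}

\subsection{Analytic Type}
A \emph{multiplier} is a bounded continuous function $m$ on $G$ with $m\Vc\subset\Vc$. The multipliers form a left-invariant algebra, which contains every continuous function that is a bounded pointwise limit of multipliers.

\begin{lemma}\label{maxprinciple}
A multiplier whose modulus attains its supremum is constant.
\end{lemma}

\begin{proof}
The reproducing formula for $mK(\cdot,x)$ gives $m(x)=\int m(z)|K(x,z)|^2\,dz$. Here $|K(x,\cdot)|^2$ is a probability density that is positive near $x$. So $m$ is constant near each point of maximum modulus, and $G$ is connected.
\end{proof}

\begin{definition}[Analytic Type]
A coherent system is of \emph{analytic type} if there is a continuous homomorphism $\chi$ of $G$ onto $\Aff$ or onto $\PSL$ such that:
\begin{enumerate}
\item[(a)] $\ker\chi$ is amenable, and conjugation by $G$ preserves its Haar measure;
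\item[(b)] with $\zeta(x)=\chi(x)i\in\C_+$, the function $F\circ\zeta$ is a multiplier for every $F\in H^\infty(\C_+)$.
\end{enumerate}
\end{definition}

In this case densities refer to $P=\chi^{-1}(\Aff)$ and $h=\im\zeta$. Condition~(a) gives $w_P=w_{\Aff}\circ\chi$, so this choice is allowed, and it agrees with our convention when $G$ is amenable.

\begin{example}[Cauchy Wavelets]\label{cauchy}
Let $\Aff$ act on $H^2(\R)$ by $\psi\mapsto a^{-1/2}\psi((t-b)/a)$. A \emph{generalized Cauchy wavelet} is given by
\begin{equation}\label{cauchydef}
\hat\psi(\omega)=C\,\omega^se^{-z\omega}\quad(\omega>0),\qquad C\ne0,\quad\re s>0,\quad\re z>0.
\end{equation}
By the Paley--Wiener theorem, $\Vc$ consists of the functions $a^{1/2+\bar s}F(b+i\bar za/2\pi)$, where $F$ ranges over a weighted Bergman space of $\C_+$. Up to an element of $\Aff$, the argument of $F$ is $\chi(b,a)i$ for one of the automorphisms \eqref{auto}. So the system is of analytic type. It is $\ell^2$-localized by the mean value inequality.
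\end{example}

\subsection{The Classification}

\begin{theorem}\label{main}
Let $\{g_x\}_{x\in G}$ be a coherent system of a connected Lie group, and consider the condition
\begin{equation}\tag{N}
\text{$G$ is amenable and unimodular, or the system is of analytic type.}
\end{equation}
\begin{enumerate}
\item[(a)] If (N) holds, then every Riesz sequence has $D^+\le1$. If in addition $g$ is $\ell^2$-localized, then every frame has $D^-\ge1$.

\smallskip
\item[(b)] If (N) fails, then the counting property fails.

\smallskip
\item[(c)] If (N) fails and $G$ is amenable, then there are a frame $\Lambda$ and a Riesz sequence $\Lambda'$ with $D^+(\Lambda)<1<D^-(\Lambda')$.
\end{enumerate}
In particular, for $\ell^2$-localized $g$ the counting property is equivalent to (N).
\end{theorem}

\section{The Density Theorem}\label{possec}

In this section (N) holds. If $G$ is amenable and unimodular, we set $\zeta\equiv i$. Thus in both cases $h=\im\zeta$, and bounded analytic functions of $\zeta$ are multipliers. Define
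\begin{equation}\label{Adef}
A(x,y)=\int_GK(x,z)K(z,y)\,d\rho(z).
\end{equation}

\begin{lemma}\label{trace}
The map $y\mapsto K(\cdot,y)$ is continuous into $L^2(\rho)$, and
\begin{equation}\label{kernelid}
A(x,y)=\frac{\zeta(x)-\overline{\zeta(y)}}{2i}\,K(x,y).
\end{equation}
If $F\subset G$ is finite and $\Pi_F$ is the orthogonal projection onto the span of $\{g_x\}_{x\in F}$, then $\int\norm{\Pi_Fg_z}^2\,d\rho(z)\le h(F)$. Equality holds when these vectors are independent.
\end{lemma}

\begin{proof}
Let $A'$ be the right side of \eqref{kernelid}. The multipliers $m_\eps=\zeta/(1-i\eps\zeta)$ have $\im m_\eps\ge0$, and the reproducing formula gives
$$\int K(x,z)\,\im m_\eps(z)\,K(z,y)\,dz=\frac{m_\eps(x)-\overline{m_\eps(y)}}{2i}\,K(x,y).$$
Let $\eps\downarrow0$. By Fatou's lemma, $A$ is well defined and $A'-A$ is positive semidefinite.

Choose $0\le\phi\in C_c(G)$ with $\phi^\flat=1$, and let $f(z)=\int|K(z,y)|^2\phi(y)\,dy$. Then $f^\flat=1$ as well, so \eqref{weil} gives
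$$\int\phi(y)A(y,y)\,dy=\int f\,d\rho=\int\phi\,d\rho=\int\phi(y)A'(y,y)\,dy.$$
Translating by $P$, we find that $A(y,y)=A'(y,y)$ on a dense set. By positivity, $A=A'$ on that set. Since $A'$ is continuous, $K(\cdot,y_n)$ is Cauchy in $L^2(\rho)$ whenever $y_n\to y$ from within that set, and its limit must be $K(\cdot,y)$. This proves the first sentence.

If the vectors are independent, then the integral equals $\tr(K_F^{-1}A_F)$, where $K_F$, $A_F$ are the restrictions to $F\times F$. By \eqref{kernelid} this trace is $h(F)$. In general, pass to a maximal independent subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
The index set of a Bessel sequence has a bounded number of points in each unit ball. Fix $\eta>0$, and write $\Omega=u\Omega_n$.

Let $\Lambda$ be a Riesz sequence with lower bound $c$, and let $F=\Lambda\cap\Omega$. By Lemma~\ref{trace} and the compactness of $P\backslash G$, there is an $r$ such that $\int_{G\setminus B_r(y)}|K(z,y)|^2\,d\rho(z)\le\eta h(y)$ for all $y$. We have $\norm{\Pi_Fg_z}^2\le1$ and $\norm{\Pi_Fg_z}^2\le c^{-1}\sum_{y\in F}|K(z,y)|^2$. Therefore
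$$h(F)\le\rho(\Omega B_r)+\eta\,c^{-1}h(F).$$
Letting $n\to\infty$ and then $\eta\to0$ gives $D^+(\Lambda)\le1$.

Now let $g$ be $\ell^2$-localized and let $\Lambda$ be a frame. The counting measures of the sets $z^{-1}\Lambda$, $z\in G$, satisfy the hypotheses of Lemma~\ref{local}. Indeed, the tail condition holds for $f=g_y$ by localization, and hence for all $f$ by the Bessel bound. Apply the lemma to a polynomial that vanishes at $0$ and is close to $1$ between the frame bounds. We obtain an $r$ with $\norm{\Pi_{\Lambda\cap B_r(z)}g_z}^2\ge1-\eta$ for all $z$. Lemma~\ref{trace} now yields
$$(1-\eta)\rho(\Omega)\le h(\Lambda\cap\Omega B_r)\le h(\Lambda\cap\Omega)+C\rho(\partial_{r+1}\Omega),$$
and so $D^-(\Lambda)\ge1$.
\end{proof}

\section{Overcompleteness of Reweighted Systems}\label{weightsec}

\subsection{Rounding and Discretization}
The \emph{diagonal} of a frame $\{f_i\}_{i\in I}$ with canonical dual $\{\tilde f_i\}_{i\in I}$ is the sequence $\ip{f_i}{\tilde f_i}$.

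\begin{theorem}\label{rounding}
Let $\{f_i\}_{i\in I}$ be a frame, let $\{I_k\}$ be a partition of $I$ into sets of bounded size, and put $m_k=\sum_{i\in I_k}\ip{f_i}{\tilde f_i}$. Then there are $J,J'\subset I$ such that:
\begin{enumerate}
\item[(a)] $\{f_i\}_{i\in J}$ is a frame and $\#(J\cap I_k)\le m_k+3$ for all $k$;
\item[(b)] $\{f_i\}_{i\in J'}$ is a Riesz sequence and $\#(J'\cap I_k)\ge m_k-3$ for all $k$.
\end{enumerate}
\end{theorem}

This is a local counterpart of the selection theorems in \cite{BCL11}, \cite{BV25}, \cite{BV26}, which control Beurling densities in settings where a density theorem is available. It is proved in Appendix~\ref{appendix}.

We also need Bownik's sharpening \cite[Sec.~7]{Bow24} of the Freeman--Speegle theorem \cite{FS19}. It states that if $\{f_x\}$ is a norm-bounded continuous Parseval frame for a separable Hilbert space and $0<\eps<1$, then there are $\sigma>0$ and points $x_n$ with
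\begin{equation}\label{tight}
(1-\eps)I\le\sigma\sum_nf_{x_n}\otimes f_{x_n}\le(1+\eps)I.
\end{equation}
The diagonal of $\{f_{x_n}\}$ then lies between $\sigma\norm{f_{x_n}}^2/(1+\eps)$ and $\sigma\norm{f_{x_n}}^2/(1-\eps)$.

The same $\sigma$ and $x_n$ can be used for finitely many such families $\{f_x^l\}_{x\in G}$. To see this, apply the theorem to $\bigoplus_l\pm f^l_x$, where the signs are additional variables with the uniform distribution, and compress \eqref{tight} to each summand.

\subsection{A Criterion for the Failure of Counting}
For real $\xi\in L^\infty(G)$ let $T_\xi=\int\xi(x)\,g_x\otimes g_x\,dx$, so that $\norm{T_\xi}\le\norm{\xi}_\infty$. If $|\xi|\le\frac12$, then
$$f_x^\xi=(1+\xi(x))^{1/2}(I+T_\xi)^{-1/2}g_x$$
is a continuous Parseval frame. A family $\{f^\xi_{x_n}\}$ is a frame or a Riesz sequence exactly when $\{g_{x_n}\}$ is. The function $p_\xi(x)=\norm{f^\xi_x}^2$ takes values in $[\frac13,3]$, and
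\begin{equation}\label{neumann}
p_\xi=1+\sum_{j\ge1}(-1)^jq_j(\xi),\qquad q_j(\xi)(x)=\ip{T_\xi^jg_x}{g_x}-\xi(x)\ip{T_\xi^{j-1}g_x}{g_x}.
\end{equation}
Let $\Wc$ be the closed real linear span, in the supremum norm, of the functions $p_\xi-1$ with $\xi$ continuous and $|\xi|\le\frac12$.

\begin{proposition}\label{paradox}
If $\Wc$ contains a function with positive infimum, then the counting property fails.
\end{proposition}

\begin{proof}
Some finite integer combination of the functions $p_\xi-p_0$ has positive infimum. Separating its positive and negative terms, we obtain $\eta>0$ and two averages
$$p=\frac1r\sum_{l=1}^rp_{\xi_l},\qquad p'=\frac1r\sum_{l=1}^rp_{\xi_l'},\qquad\text{with}\quad p'\ge(1+\eta)p.$$
Choose $\eps$ with $(1+\eta)(1-\eps)>1+\eps$, and choose $\sigma$ and $x_n$ so that \eqref{tight} holds for all $2r$ families $f^{\xi_l}$, $f^{\xi'_l}$.

Let $N$ be a large multiple of $r$. Form the orthogonal direct sum of $N$ frames, namely $N/r$ copies of each $\{f^{\xi_l}_{x_n}\}_n$. Apply Theorem~\ref{rounding}(a), grouping together the $N$ vectors with the same index $n$. We get $N$ subframes of $\{g_{x_n}\}$ that together use each index $n$ at most
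$$\frac{N\sigma p(x_n)}{1-\eps}+3$$
times. Likewise, with $M=N-r$, Theorem~\ref{rounding}(b) and the weights $\xi'_l$ give $M$ Riesz subsequences that together use each index $n$ at least
$$\frac{M\sigma(1+\eta)p(x_n)}{1+\eps}-3$$
times. Since $p\ge\frac13$, the second number exceeds the first for every $n$ once $N$ is large.

Hence the disjoint union of the $N$ frames can be distributed among the $M$ Riesz sequences. Move its points to distinct positions, keeping $\sum\norm{g_\lambda-g_{\lambda'}}^2$ small enough to preserve these finitely many frames and Riesz sequences. Finally, merge frames until $M+1$ remain.
\end{proof}

\subsection{Random Weights}\label{randomsec}
Fix a closed subgroup $P$ with $P\backslash G$ compact and a real function $\phi\in C_c(G)$. We first note that $q_j(\phi)^\flat$ converges absolutely and is continuous. Indeed, $|\ip{T_\phi^jf}{f}|\le\norm{\phi}_\infty^{j-1}\ip{T_{|\phi|}f}{f}$, and $\int_P\pi(u)T_{|\phi|}\pi(u)^*\,du=T_{|\phi|^\flat}$ is bounded. So the first term of $q_j(\phi)$ averages to $\ip{Tg_x}{g_x}$ for a bounded operator $T$. The second term lies in $C_c(G)$.

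Partition $P$ into the Voronoi cells $U_n$ of a maximal $1$-separated subset, and let $v=\sup_n|U_n|$, measured in $P$. Given $0\le\delta\le1$, activate each cell independently with probability $\delta|U_n|/v$. In each active cell choose a point $u_n$ uniformly, and set
$$\xi(x)=\sum_{n\text{ active}}\phi(u_n^{-1}x).$$
These functions are bounded by a constant $C$ and uniformly equicontinuous, independently of $\delta$ and of the outcome. For $|s|\le1/(2C)$, the functions $p_{s\xi}$ are then uniformly equicontinuous too.

\begin{lemma}\label{expansion}
The expectation $\E\,q_j(\xi)$ is a polynomial in $\delta$ of degree at most $j$, whose coefficients are bounded functions on $G$. Its constant term is $0$, and its linear coefficient is $q_j(\phi)^\flat/v$.
\end{lemma}

\begin{proof}
First use only the cells $U_1,\dots,U_N$. Since $q_j$ is the diagonal of a $j$-linear form, we can expand it. A term that involves $l$ distinct cells has expectation proportional to $\delta^l$, and the terms with $l=1$ add up to $(\delta/v)\int_{U_1\cup\dots\cup U_N}q_j(\phi)(u^{-1}x)\,du$. As $N\to\infty$ the operators $T_\xi$ converge strongly, so the polynomials converge for each $x$ and $\delta$. Thus their coefficients converge. The limits are bounded because $|q_j(\xi)|\le2C^j$.
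\end{proof}

To pass from expectations to actual weights we use the Lov\'asz local lemma in the following form.

\begin{lemma}\label{lll}
Given $\Delta$ and $\eta>0$, there is an $n_0$ with the following property. Let $Y_\alpha$ be countably many real random variables with $|Y_\alpha|\le3$. Assume that each depends on finitely many members of a family of independent finitely valued variables, and shares such a variable with at most $\Delta$ others. Then for any partition of the indices into finite blocks $b$ of size at least $n_0$, some outcome satisfies $|\sum_{\alpha\in b}(Y_\alpha-\E Y_\alpha)|\le\eta\,\#b$ for all $b$.
\end{lemma}

\begin{proof}
Subdivide so that $n_0\le\#b<2n_0$. Each block splits into $\Delta+1$ classes of independent variables. By Hoeffding's inequality, a block fails with probability at most $2(\Delta+1)e^{-cn_0}$, where $c=c(\Delta,\eta)>0$. Its failure is independent of all but $2n_0\Delta$ other failures. For large $n_0$ the local lemma \cite[Ch.~5]{AlS16} handles any finite set of blocks, and compactness handles them all.
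\end{proof}

The variables $p_{s\xi}(x)$ fit this framework up to an arbitrarily small uniform error. First, by \eqref{neumann}, Lemma~\ref{local}, and left invariance, the value $p_{s\xi}(x)$ changes uniformly little if $\xi$ is replaced by $\xi\one_{B_r(x)}$ with $r$ large. Second, it changes uniformly little if each $u_n$ is moved to a fine finite net in $U_n$. Let $\hat p(x)$ be the result of both changes. When $x$ runs through a separated set, the variables $\hat p(x)$ satisfy the assumptions of Lemma~\ref{lll} for some $\Delta$.

\begin{proposition}\label{inW}
We have $q_j(\phi)^\flat\in\Wc$ for all $j\ge1$ and all real $\phi\in C_c(G)$.
\end{proposition}

\begin{proof}
Let $\{x_\alpha\}$ be a maximal $\eps$-separated subset of $G$, and take independent copies $\xi_1,\dots,\xi_N$ of $\xi$. Apply Lemma~\ref{lll} to the variables $\hat p_l(x_\alpha)$, with one block of size $N$ for each $\alpha$. This is possible for large $N$, since $\Delta$ does not depend on $N$. By equicontinuity, some outcome makes $\frac1N\sum_lp_{s\xi_l}$ uniformly as close to $\E\,p_{s\xi}$ as we wish. Hence
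$$\E\,p_{s\xi}-1=\sum_{j\ge1}(-s)^j\,\E\,q_j(\xi)$$
belongs to $\Wc$ for all small $s$ and all $\delta$. The series converges uniformly, so its coefficients lie in $\Wc$. By Lemma~\ref{expansion}, so does $q_j(\phi)^\flat$.
\end{proof}

\section{Rigidity}\label{rigidsec}

In this section $G$ is not both amenable and unimodular.

\subsection{Stationary Principal Minors}
Let $G_0=\{x:g_x\in\C g\}$. The function $\ip{g}{g_x}$ is uniformly continuous and square integrable, so it vanishes at infinity, and $G_0$ is a compact subgroup. Moreover $\dim G/G_0\ge2$. Otherwise $G$ would act isometrically on a point, a line, or a circle, with compact kernel and abelian image, and it would be amenable and unimodular.

Let $X\subset G$ be a set of representatives for a dense set of distinct cosets in $G/G_0$.

\begin{lemma}\label{nocut}
Let $T$ be bounded and invertible, and let $X=X_1\cup X_2$, where each $X_i$ has at least two points. Then the kernel $\ip{Tg_y}{Tg_x}$ has rank at least $2$ on $X_1\times X_2$.
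\end{lemma}

\begin{proof}
The closures of $X_1$ and $X_2$ cover the manifold $G/G_0$, which is connected and remains so after a point is removed. So they have two points in common. The Gram determinant of the corresponding two vectors is nonzero, and so is a nearby minor on $X_1\times X_2$.
\end{proof}

Let $t=(t_z)_{z\in X}$ be nonnegative and finitely supported, and let $\Phi=\mathrm{diag}(t)$. Define
$$D(t)=\det(I+\Phi K),\qquad R(t)=K(I+\Phi K)^{-1}.$$
These can be computed on any finite set that contains the support of $t$ and the entries in question. We have $D>0$ and $R_{xy}=\ip{(I+\sum t_z\,g_z\otimes g_z)^{-1}g_y}{g_x}$. Given a Hermitian kernel $L$ on $X$, a dot will denote the derivative at $\eps=0$ when $K$ is replaced by $K+\eps L$. Thus $\dot D\equiv0$ means that all principal minors are stationary.

The next result is an infinitesimal Hermitian relative of Loewy's theorem on matrices with equal principal minors \cite{Loe86}. The idea of studying such questions by factoring the polynomials $D^2|R_{xy}|^2$ appears in \cite{AV24}.

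\begin{proposition}\label{minors}
Assume that $\dot D\equiv0$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $L(x,y)=i(\theta(x)-\theta(y))K(x,y)$ for some $\theta\colon X\to\R$.
\item[(b)] There are unimodular numbers $e_x$ such that $\bar e_xe_yK(x,y)$ is real on $X\times X$.
\end{enumerate}
If (b) holds and $\bar e_xe_yL(x,y)$ is also real, then $L=0$.
\end{proposition}

\begin{proof}
Writing $\partial_z=\partial/\partial t_z$, we have
\begin{equation}\label{derivs}
\partial_x\partial_y\log D=-R_{xy}R_{yx},\qquad\partial_zR_{xy}=-R_{xz}R_{zy}.
\end{equation}
These identities hold for any matrix in place of $K$. So does the following observation. If there is a directed path from $x$ to $y\ne x$ along nonzero entries, then $R_{xy}\not\equiv0$, since a shortest path contributes to $K-K\Phi K+\cdots$ a monomial that no other path contributes. For our kernel such a path always exists, because $G$ is connected. The first identity and $\dot D\equiv0$ give
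\begin{equation}\label{modulus}
\re\bigl(\dot R_{xy}\overline{R_{xy}}\bigr)\equiv0.
\end{equation}
In particular $\dot R_{xx}=0$. Write $x\sim y$ if $\dot R_{xy}\equiv i\theta_{xy}R_{xy}$ for a real constant $\theta_{xy}$. Write $x\approx y$ if all values of $R_{xy}$ lie on one line through $0$.

\smallskip
\emph{Step 1: for $x\ne y$, either $x\sim y$ or $x\approx y$.}
Suppose not. Then both relations already fail for $t$ supported in some finite set $Z\ni x,y$, and we may assume that $R_{xy}(t^0)\ne0$ for some such $t^0$. Put $K^0=R(t^0)$ and
$$K'(z,z')=K^0(z,z')-K^0(z,y)K^0(x,z')/K^0(x,y).$$
Row $x$ and column $y$ of $K'$ vanish. The directed graph of nonzero entries of $K'$ on $X\setminus\{x,y\}$ is strongly connected. Otherwise that set splits into nonempty parts $Y_1$, $Y_2$ with $K'=0$ on $Y_1\times Y_2$. Then $K^0$ has rank one on $(Y_1\cup\{x\})\times(Y_2\cup\{y\})$, contrary to Lemma~\ref{nocut}. Enlarge $Z$ so that $Z'=Z\setminus\{x,y\}$ has at least two points and is itself strongly connected.

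For $t$ supported in $Z$, let $Q=DR_{xy}$. The formula for the determinant of a rank one perturbation gives
$$Q(t^0+s)=Q(t^0)\det\bigl(I+\mathrm{diag}(s)K'\bigr).$$
So $Q$ is a polynomial in $(t_z)_{z\in Z'}$ of degree at most one in each variable. The same formula holds for $K+\eps L$, so the same is true of $\dot Q=D\dot R_{xy}$.

Apply \eqref{derivs} and the observation on paths to $K'$. We find that $\partial_z\partial_{z'}\log Q\not\equiv0$ for all distinct $z,z'\in Z'$. Hence $Q$ involves every one of these variables. It is also irreducible over $\C$, because two factors would have to depend on disjoint sets of variables.

By \eqref{modulus}, $Q$ divides $\dot Q\,\overline Q$, where the bar conjugates coefficients. If $Q$ divides $\overline Q$, then $x\approx y$ on $Z$. Otherwise $Q$ divides $\dot Q$. The quotient is constant by degrees and imaginary by \eqref{modulus}, so $x\sim y$ on $Z$. Either case is a contradiction.

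\smallskip
\emph{Step 2: conclusion.}
Both relations are reflexive and symmetric. Suppose $x\sim y$ and $x\sim z$. Differentiating the second identity in \eqref{derivs} and cancelling $R_{xz}\not\equiv0$, we get $z\sim y$, with $\theta_{zy}=\theta_{xy}-\theta_{xz}$. The same identity shows that $\approx$ is transitive, and that the angles of the lines are additive modulo $\pi$.

If two equivalence relations together contain all pairs, then one of them does. Fixing a base point and setting $t=0$, we obtain (a) or (b). In the situation of the last assertion, $R_{xy}$ and $\dot R_{xy}$ lie on the same line, so \eqref{modulus} forces $\dot R\equiv0$.
\end{proof}

\subsection{Construction of the Analytic Structure}
Let $\mathrm{Rad}$ be the largest closed normal amenable subgroup of $G$, with Lie algebra $\fr r$. Then $G/\mathrm{Rad}$ is semisimple with trivial center and no compact factors, and $\fr g=\fr r\oplus\fr s$ for a semisimple subalgebra $\fr s$. Take an Iwasawa decomposition $\fr s=\fr k\oplus\fr a\oplus\fr n$. From now on, $P$ is the preimage in $G$ of the subgroup $\exp\fr a\exp\fr n$ of $G/\mathrm{Rad}$. It is closed, amenable, and cocompact. If $G$ is amenable, then $P=G$.

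\begin{proposition}\label{structure}
If a probability measure $\nu$ on $P\backslash G$ annihilates all the functions $q_j(\phi)^\flat$, then the system is of analytic type.
\end{proposition}

\begin{proof}
\emph{Step 1: the minors are stationary.}
Define $\rho$ by \eqref{weil}, so that $\int q_j(\phi)\,d\rho=0$ for all $j$ and $\phi$. For $j=1$ this says that $d\rho=h\,dx$, where
$$h(y)=\int|K(z,y)|^2\,d\rho(z).$$
In particular, $h$ is locally integrable. It is positive near each point of the support of $\rho$. That support is therefore open and closed, and $h>0$ everywhere.

Where $h$ is finite, define $A$ by \eqref{Adef}, and put
$$L(x,y)=A(x,y)-\tfrac12\bigl(h(x)+h(y)\bigr)K(x,y).$$
Let $\kappa_j$ be the symmetrization of $L(x_j,x_1)K(x_1,x_2)\cdots K(x_{j-1},x_j)$. Fubini's theorem and cyclic symmetry give
\begin{equation}\label{cj}
\int q_j(\phi)\,d\rho=\int_{G^j}\kappa_j(x_1,\dots,x_j)\,\phi(x_1)\cdots\phi(x_j)\,dx_1\cdots dx_j.
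\end{equation}
By polarization, $\kappa_j=0$ almost everywhere.

Now $\kappa_j$ is a continuous function of the points $(x_l,K(\cdot,x_l))$ of $G\times L^2(\rho)$. Let $X'$ be the set of those $x$ with $h(x)<\infty$ whose point lies in the support of the image of Haar measure. Then $X'$ is conull, and every $\kappa_j$ vanishes on all of $(X')^j$. For small $t$,
\begin{equation}\label{Ddot}
\dot D=D\tr\bigl((I+K\Phi)^{-1}L\Phi\bigr)=D\sum_{j\ge1}(-1)^{j-1}\!\sum_{x_1,\dots,x_j}\!\kappa_j(x_1,\dots,x_j)\,t_{x_1}\cdots t_{x_j}.
\end{equation}
So Proposition~\ref{minors} applies to a set $X$ of coset representatives for $X'$.

In case (b) of that proposition, $\bar e_xe_yK(x,z)K(z,y)$ is real for $z\in X$. It is a continuous function of the coset $zG_0$, so it is real for all $z$. Then $\bar e_xe_yL(x,y)$ is real, and $L=0$. Thus (a) holds in either case. Extend $\theta$ to be constant on cosets and set $\zeta=-2\theta+ih$. We obtain \eqref{kernelid} on $X'\times X'$.

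\smallskip
\emph{Step 2: multipliers.}
Let $m=(\zeta-i)/(\zeta+i)$. On $X'$ the kernel
$$\bigl(1-m(x)\overline{m(y)}\bigr)K(x,y)=\frac{4A(x,y)}{(\zeta(x)+i)\,\overline{(\zeta(y)+i)}}$$
is positive semidefinite. So $g_x\mapsto\overline{m(x)}g_x$ extends to a contraction on $H$. By density, every $g_x$ is an eigenvector of this contraction. Hence $m$ extends to a multiplier with $|m|\le1$, and $|m|<1$ by Lemma~\ref{maxprinciple}. Therefore $\zeta$ extends to a continuous map $G\to\C_+$. For $F\in H^\infty(\C_+)$, the function $F\circ\zeta$ is a bounded pointwise limit of polynomials in $m$, so it is a multiplier.

For $u\in P$ we have $A(ux,uy)=w_P(u)A(x,y)$. By \eqref{kernelid}, the function $\zeta(ux)-w_P(u)\zeta(x)$ is then real and locally constant in $x$. Call its value $b(u)$. Then $\chi=(b,w_P)$ is a continuous homomorphism $P\to\Aff$, and
\begin{equation}\label{equiv}
\zeta(ux)=\chi(u)\zeta(x),\qquad u\in P,\ x\in G.
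\end{equation}

\smallskip
\emph{Step 3: $\chi$ is onto.}
The character $w_P$ is nontrivial on some one-parameter subgroup of $P$. If $G$ is amenable, this is our standing assumption. Otherwise we can take that subgroup in $\exp\fr a$, because $dw_P$ restricts on $\fr a$ to the sum $\gamma$ of the positive roots, counted with multiplicity. After adding a real constant to $\zeta$, we may assume that $\chi$ maps this subgroup onto the dilations $(0,a)$.

Suppose that $\chi(P)$ contained only dilations. For real $\tau$, the multiplier $\zeta^{i\tau}$ would have $P$-invariant modulus, so it would be constant by Lemma~\ref{maxprinciple}. Then $\zeta$ would be constant, contrary to \eqref{equiv}. The dilations form a maximal subgroup of $\Aff$, so $\chi(P)=\Aff$. They lie in no proper normal subgroup, so the identity component of $P$ also maps onto $\Aff$.

If $G$ is amenable, we are done. Indeed, $w_G=w_{\Aff}\circ\chi$ says that conjugation preserves the Haar measure of $\ker\chi$, and conjugating $\chi$ within $\Aff$ arranges $\zeta(e)=i$.

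\smallskip
\emph{Step 4: the nonamenable case.}
On the Lie algebra $\fr r\oplus\fr a\oplus\fr n$ of $P$, the nonzero functional $db$ satisfies
\begin{equation}\label{bracket}
db([U,V])=dw_P(U)\,db(V)-dw_P(V)\,db(U).
\end{equation}
It vanishes on $\fr a$, since $\chi(\exp\fr a)$ commutes with the dilations. By \eqref{bracket}, it vanishes on every $\fr a$-weight space except that of weight $\gamma$.

The weight $\gamma$ is dominant and nonzero, so it is not a lowest weight of a finite-dimensional $\fr s$-module. Hence the $\gamma$-weight space of $\fr r$ lies in $[\fr n,[\fr s,\fr r]]$. But $dw_P$ vanishes on $\fr n$. It also vanishes on $[\fr s,\fr r]$, because on $\fr r$ it equals $\tr\ad_{\fr g}$. So \eqref{bracket} shows that $db=0$ on $\fr r$. This has two consequences.

First, $d\chi(\fr r)$ is an ideal contained in the line of dilations, so it is zero. Thus $\chi(\mathrm{Rad})$ is a countable normal subgroup of $\Aff$, and it is trivial. Second, $db\ne0$ on $\fr n$, so $\gamma$ is itself a positive root. This forces $\dim\fr n=1$, that is, $G/\mathrm{Rad}=\PSL$. By \eqref{auto}, $\chi$ extends to a homomorphism of $G$ onto $\PSL$ with kernel $\mathrm{Rad}$. The character $|\det\Ad|_{\fr r}|$ of $G$ is trivial on $P$, because $w_P=w_{\Aff}\circ\chi$. It therefore descends to $\PSL$ and is trivial.

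It remains to extend \eqref{equiv} to $G$. By \eqref{equiv} and cocompactness, $\zeta(x)$ depends only on $\chi(x)$ and stays within bounded hyperbolic distance of $\chi(x)i$. Fix $y\in G$. Both $\zeta(yx)$ and $\chi(y)\zeta(x)$ stay within bounded distance of $\chi(yx)i$. The difference of their Cayley transforms is therefore a multiplier that depends only on $\chi(x)$ and tends to $0$ at infinity in $\PSL$. It vanishes by Lemma~\ref{maxprinciple}. Hence $\zeta(y)=\chi(y)\zeta(e)$, and a final conjugation gives $\zeta(e)=i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Suppose that the counting property holds. By Propositions~\ref{paradox} and~\ref{inW}, the span of the functions $q_j(\phi)^\flat$ in $C(P\backslash G)$ contains no strictly positive function. By the Hahn--Banach theorem, some probability measure annihilates it. Proposition~\ref{structure} shows that (N) holds.
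\end{proof}

\subsection{Frames That Are Sparser Than Riesz Sequences}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Here $P=G$ and $d\rho=w\,dx$, where $w=w_G$. Since $|K(z,e)|=|K(z^{-1},e)|$, we have $\int|K(z,y)|^2\,d\rho(z)=w(y)$. So \eqref{cj} and \eqref{Ddot} are valid with $h=w$. The kernels $\kappa_j$ are continuous, because left translation is continuous on $L^2(\rho)$. The function $q_j(\phi)^\flat$ is a constant, namely the number \eqref{cj}, which we call $c_j(\phi)$.

By Proposition~\ref{structure}, there is a least $k$ with $\kappa_k\not\equiv0$. On a suitable finite set, the term $j=k$ of \eqref{Ddot} gives the lowest nonzero homogeneous part of $\dot D$. This part has degree at most one in each variable, so it takes both signs as $t$ ranges over real vectors. Replacing point masses by narrow bumps, we see that $c_k(\phi)$ takes both signs.

Use the random weights of Section~\ref{randomsec} with $\delta=s^k$ and $s>0$ small. By \eqref{neumann} and Lemma~\ref{expansion},
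$$\E\,p_{s\xi}=1+(-1)^kv^{-1}c_k(\phi)\,s^{2k}+O(s^{2k+1})$$
uniformly on $G$. Choose $\phi$, $s$, and $\eta>0$ so that $\E\,p_{s\xi}\le1-4\eta$.

Let $\{x_\alpha\}$ be a maximal $\eps$-separated set, with Voronoi cells $V_\alpha$. Let $\ell$ be the Lipschitz constant of $\log w$, and cut $G$ into the slabs $\{4\ell\eps j\le\log w<4\ell\eps(j+1)\}$, $j\in\mathbf Z$. The group $\ker w$ is noncompact, since $G$ is not unimodular. Consequently, for each $n_0$ there is an $r_0$ such that every $x_\alpha$ has at least $n_0$ net points of its own slab within distance $r_0$. To find them, take points more than $2\eps$ apart on the middle level set of the slab and pass to the nearest net points. In each slab, choose a maximal $3r_0$-separated set of net points, and assign every net point of the slab to a nearest chosen one. This gives blocks $b$ of size at least $n_0$ and of bounded diameter. On each set $X_b=\bigcup_{\alpha\in b}V_\alpha$, the function $w$ varies by a factor of at most $e^{6\ell\eps}$.

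Take $\eps$ small and then $n_0$ large, and apply Lemma~\ref{lll} to $Y_\alpha=|V_\alpha|\,\hat p(x_\alpha)/|B_\eps|$. By equicontinuity, some outcome satisfies
$$m_b:=\int_{X_b}p_{s\xi}(x)\,dx\le(1-3\eta)|X_b|\qquad\text{for all }b.$$
Now apply \eqref{tight} simultaneously to $f_x^{s\xi}$ and to the continuous Parseval frame that equals $(p_{s\xi}(x)/m_b)^{1/2}e_b$ for $x\in X_b$, where $\{e_b\}$ is an orthonormal basis. Call the resulting points $y_n$. The second family gives
$$(1-\eps)m_b\le\sigma\sum_{y_n\in X_b}p_{s\xi}(y_n)\le(1+\eps)m_b.$$
In particular, the sets $X_b$ contain a bounded number of points $y_n$. Theorem~\ref{rounding}(a) yields, after repeated points are deleted, a frame $\Lambda$ with
$$\#(\Lambda\cap X_b)\le\frac{1+\eps}{1-\eps}\,m_b+3\le(1-2\eta)|X_b|.$$
Hence $h(\Lambda\cap X_b)\le(1-\eta)\rho(X_b)$. Summing over the sets $X_b$ that meet $u\Omega_n$ gives $D^+(\Lambda)\le1-\eta$.

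With the opposite sign of $c_k(\phi)$ we have $\E\,p_{s\xi}\ge1+4\eta$ for some $\eta>0$. The same argument, with Theorem~\ref{rounding}(b), gives a Riesz sequence $\Lambda'$ with $D^-(\Lambda')\ge1+\eta$.
\end{proof}

\section{New Implications for Wavelets and Discrete Series}\label{appsec}

Let $c_\psi^\pm=\int_0^\infty|\hat\psi(\pm\omega)|^2\,d\omega/\omega$. The functions $a^{-1/2}\psi((t-b)/a)$ form a coherent system for $H^2(\R)$ when $\psi\in H^2(\R)$ and $0<c_\psi^+<\infty$. They form one for $L^2(\R)$ when $\psi\in L^2(\R)$ and $0<c_\psi^\pm<\infty$. We then call $\psi$ a \emph{wavelet} for that space. In the next theorem, densities are measured relative to $db\,da/a^2$.

\begin{theorem}\label{wavelets}\
\begin{enumerate}
\item[(a)] Let $\psi$ be a wavelet for $H^2(\R)$, and put $d_\psi=\norm{\psi}_2^2/c_\psi^+$. If $\psi$ has the form \eqref{cauchydef}, then all frames have $D^-\ge d_\psi$ and all Riesz sequences have $D^+\le d_\psi$. Otherwise the counting property fails, and there are a frame $\Lambda$ and a Riesz sequence $\Lambda'$ with $D^+(\Lambda)<d_\psi<D^-(\Lambda')$.

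\smallskip
\item[(b)] For every wavelet for $L^2(\R)$ the counting property fails, and there are a frame $\Lambda$ and a Riesz sequence $\Lambda'$ with $D^+(\Lambda)<D^-(\Lambda')$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (a), the normalized Haar measure is $d_\psi\,db\,da/a^2$. By Theorem~\ref{main} and Example~\ref{cauchy}, we only have to determine the wavelets of analytic type. For such a wavelet, $\chi$ is an automorphism \eqref{auto}. Taking $F(z)=e^{2\pi iz}$, we see that $e^{2\pi i\kappa b}e^{2\pi i(i-c)a}$ is a multiplier.

After a Fourier transform in $b$, the elements of $\Vc$ are the functions $\sqrt a\,\hat f(\omega)\overline{\hat\psi(a\omega)}$. Fix a half-line on which $\hat\psi\not\equiv0$. For almost every $\omega$ in it, the function $a\mapsto e^{2\pi i(i-c)a}\overline{\hat\psi(a\omega)}$ must be a multiple of $a\mapsto\overline{\hat\psi(a(\omega+\kappa))}$. Put
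$$\Theta(\omega)=\overline{\hat\psi(\omega)}\,e^{-2\pi i(i-c)\omega/\kappa}.$$
Then, as functions of $a$, $\Theta(a\omega)$ is a multiple of $\Theta(a(\omega+\kappa))$.

The numbers $r>0$ for which $\Theta(r\,\cdot)$ is a multiple of $\Theta$ on our half-line form a group. It contains a set of positive measure, so it is all of $(0,\infty)$. The multiples form a measurable character, so $\Theta(\omega)=\overline C|\omega|^{\bar s}$ for some $C\ne0$ and $s\in\C$. Thus $|\hat\psi(\omega)|=|C|\,|\omega|^{\re s}e^{-2\pi\omega/\kappa}$ on the half-line. This can be square integrable only on the half-line where $\kappa\omega>0$. So no wavelet for $L^2(\R)$ is of analytic type. For $H^2(\R)$ we obtain \eqref{cauchydef}, where $\re s>0$ because $c_\psi^+<\infty$.
\end{proof}

Part (a) applies to the Laguerre wavelets of positive order. Hence the Nyquist rate that holds for their Fuchsian orbits \cite{RV22}, \cite{AS22} does not extend to arbitrary sets.

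\begin{corollary}\label{others}\
\begin{enumerate}
\item[(a)] Suppose that for some $U\in\fr g$ the number $\tr\ad U$ is not an eigenvalue of $\ad U$. Then every coherent system of $G$ fails the counting property. This applies to $\R^d\rtimes D$ for $d\ge2$ and every closed connected $D\subset\mathrm{GL}_d(\R)$ that contains the positive scalars. It also applies to the connected shearlet group of $\R^2$.

\smallskip
\item[(b)] If $G/\mathrm{Rad}$ is neither trivial nor $\PSL$, then every coherent system of $G$ fails the counting property.

\smallskip
\item[(c)] If $\fr g=\fr{sl}_2(\R)$, $\pi$ is irreducible, and the counting property holds, then $g$ is an extreme weight vector for a maximal compact subgroup.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Since $0$ is always an eigenvalue, $G$ is not unimodular. If the system were of analytic type, $\chi$ would therefore map onto $\Aff$, and $\tr\ad U=\tr\ad(d\chi(U))$. The latter number is an eigenvalue of $\ad(d\chi(U))$, and hence of $\ad U$. In the first example, the generator of the scalars has eigenvalues $0$ and $1$ and trace $d$. For shearlets, the generator of the parabolic dilations has eigenvalues $0,\frac12,\frac12,1$ and trace $2$.

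\smallskip
(b) This is immediate from Theorem~\ref{main}(b).

\smallskip
(c) The system is of analytic type. The center of $G$ lies in $G_0$, so it is finite, and the stabilizer of $i$ is a maximal compact subgroup. Its weights in the discrete series $\pi$ are simple and form a one-sided progression. Multiplication by $m=(\zeta-i)/(\zeta+i)$ is injective on $\Vc\cong H$ and shifts weights by one step. So the orthogonal complement of its range is the extreme weight space. This space contains $g$, because $m(e)=0$.
\end{proof}

The systems in (c) are the normalized kernels of the weighted Bergman spaces of the disc, which are the subject of Seip's theorem.

\appendix
\section{Proof of the Rounding Theorem}\label{appendix}

We use the method of Marcus, Spielman, and Srivastava. The following facts are taken from \cite[Secs.~3--5]{MSS15}; for the smallest root in (i), see also \cite{MSS22}.

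\begin{enumerate}
\item[(i)] Let $v_l$ be finitely many independent, finitely valued random vectors in $\C^d$. Then
$$\E\det\Bigl(\sum_lv_l\otimes v_l-xI\Bigr)=\prod_l(1+\partial_l)\det\Bigl(\sum_lz_l\,\E(v_l\otimes v_l)-xI\Bigr)\Big|_{z=0}.$$
This polynomial in $x$ has only real roots. For some outcome, the least eigenvalue of $\sum v_l\otimes v_l$ is at least its smallest root.

\smallskip
\item[(ii)] If $C_k\ge0$ and $x\in\R$, then $\det(\sum z_kC_k-xI)$ is real stable or identically zero. The operators $1+\partial_k$ preserve real stability. A real stable polynomial has only real roots on each real line parallel to an axis, unless it vanishes identically there.

\smallskip
\item[(iii)] Say that $z$ is \emph{above the roots} of a real stable $Q$ if $Q(z')>0$ for all $z'\ge z$. On the set of such points, each $\Psi_i^Q=\partial_iQ/Q$ is nonnegative, and it is nonincreasing and convex in each coordinate.
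\end{enumerate}

The next lemma moves a barrier in one variable many times, at the cost of a single lost step.

\begin{lemma}\label{barrier}
Let $t>0$ and $\tau=t/(1+t)$. Suppose that $z$ is above the roots of a real stable $Q$, and that $\Psi_i^Q(z)\le1/t$ for all $i$. Then, for $n\ge1$, the same holds for $(1+\partial_k)^nQ$ at the point $z-(n-1)\tau e_k$.
\end{lemma}

\begin{proof}
Let $Q_l=(1+\partial_k)^lQ$ and $z^l=z-l\tau e_k$. We first show by induction that $z^l$ is above the roots of $Q_l$ and that $\Psi_k^{Q_l}(z^l)\le1/t$.

Assume this for $l$. By (iii), for each $z'\ge z^l$ the roots of $Q_l$ on the line $z'+\R e_k$ lie at distance at least $t>\tau$ to the left of $z'$. So $z^{l+1}$ is above the roots of $Q_l$, and hence above those of $Q_{l+1}=Q_l(1+\Psi_k^{Q_l})$.

The bound is the one-variable estimate of \cite{BSS12}. Let $d_j$ be the distances from $z^l$ to the roots on its line, and let $d_j'=d_j-\tau$. Put $\Psi=\sum1/d_j\le1/t$ and $\Delta=\sum1/d_j'-\Psi=\tau\sum1/(d_jd_j')$. Then
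$$\Psi_k^{Q_{l+1}}(z^{l+1})=\Psi+\Delta-\frac{\sum1/d_j'^2}{1+\Psi+\Delta}.$$
We have $1+\Psi\le1/\tau$, and Cauchy--Schwarz gives $\Delta^2\le\tau^2\Psi\sum1/(d_jd_j'^2)$. Therefore
$$\Delta(1+\Psi+\Delta)\le\sum\frac1{d_jd_j'}+\sum\frac{\tau}{d_jd_j'^2}=\sum\frac1{d_j'^2},$$
which completes the induction.

Now let $i$ be arbitrary. At $z^l$ we have $1/(1+\Psi_k^{Q_l})\ge\tau$, so (iii) gives
$$\Psi_i^{Q_{l+1}}(z^l)=\Psi_i^{Q_l}(z^l)+\frac{\partial_k\Psi_i^{Q_l}(z^l)}{1+\Psi_k^{Q_l}(z^l)}\le\Psi_i^{Q_l}(z^l)+\tau\,\partial_k\Psi_i^{Q_l}(z^l)\le\Psi_i^{Q_l}(z^{l-1}).$$
Iterating, $\Psi_i^{Q_n}(z^{n-1})\le\Psi_i^Q(z+\tau e_k)\le1/t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rounding}]
We may assume that the frame is Parseval, so that $m_k=\sum_{i\in I_k}\norm{f_i}^2$. Let $M\ge\sup_k\#I_k$, and set
$$\theta=\frac M{M+\frac12},\qquad(1+t)^2=\frac{M+1}{M+\frac12},\qquad a_k=m_k+\tfrac12,\qquad n_k=\lfloor m_k\rfloor+3,$$
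with $t>0$. Since $m_k\le M$, we have $m_k\le\theta a_k$ and $n_k-1\ge(1+t)^2a_k$.

\smallskip
(a) Let $E$ be a finite-dimensional subspace, and let $f_i'$ be the projection of $f_i$ onto $E$. The operators $C_k=(\theta a_k)^{-1}\sum_{i\in I_k}f_i'\otimes f_i'$ on $E$ have trace at most $1$. Keep finitely many $k$, enough so that $\sum a_kC_k\ge I$. For each of them take $n_k$ independent copies of the vector $(\#I_k/(\theta a_k))^{1/2}f_i'$, where $i$ is uniform in $I_k$. The polynomial in (i) is then
$$\prod_k(1+\partial_k)^{n_k}\det\Bigl(\sum_kz_kC_k-xI\Bigr)\Big|_{z=0}.$$

Fix $x\le t^2$. At the point $z_k=t(1+t)a_k$ the matrix is at least $tI$. So this point is above the roots of the determinant, and all $\Psi_k\le1/t$ there. Apply Lemma~\ref{barrier} once for each $k$. Since $(n_k-1)\tau\ge t(1+t)a_k$, we end at a point $z\le0$. Hence the displayed polynomial is positive for all $x\le t^2$.

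By (i), some outcome has $\sum v_l\otimes v_l\ge t^2I$. Each index is drawn at most $M+3$ times, and $\#I_k/(\theta a_k)\le2M+1$. So the set $J_E$ of drawn indices has at most $n_k$ elements in $I_k$, and
$$\sum_{i\in J_E}|\ip{f}{f_i}|^2\ge\frac{t^2}{(2M+1)(M+3)}\,\norm{f}^2,\qquad f\in E.$$
Let $E$ increase through a sequence with dense union, and pass to a subsequence along which $\one_{J_E}$ converges pointwise to some $\one_J$. By dominated convergence, $J$ satisfies the same inequality on the union, and hence for all $f$.

\smallskip
(b) By Naimark's theorem we can write $f_i=\Pi e_i$, where $\Pi$ is an orthogonal projection on $\ell^2(I)$. Apply (a) to the Parseval frame $\{\Pi^\perp e_i\}$ for the range of $\Pi^\perp$. We obtain a set $J$ and a lower frame bound $c>0$, with $\#(J\cap I_k)\le\#I_k-m_k+3$. Let $J'=I\setminus J$. Then $\#(J'\cap I_k)\ge m_k-3$ and $\norm{\one_{J'}\Pi^\perp}^2\le1-c$. Consequently $\norm{\Pi y}^2\ge c\norm{y}^2$ for every $y$ supported in $J'$, which is the lower Riesz bound.
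\end{proof}

\end{document}
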